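\documentclass[fleqn]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\def\Z{{\mathbf Z}}
\def\Q{{\mathbf Q}}
\def\R{{\mathbf R}}
\def\SL{\mathrm{SL}}
\def\dist{\mathrm{dist}}
\def\cd{\mathrm{cd}_{\mathbf Q}}
\def\str{\rightarrow}

\title{$\SL_n(\Z)$ Is Not Asynchronously Automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{automatic group, asynchronously automatic group, regular
language, normal form, arithmetic group, nilpotent group,
cohomological dimension, distortion}
\subjclass[2020]{20F10, 20F65, 20G30, 20J06, 68Q45}

\begin{document}

\begin{abstract}
An automatic structure on a group is a regular language of normal
forms in which the paths of neighbouring elements stay close when
they are traversed at equal speeds. In an asynchronous automatic
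structure the speeds may be chosen freely. Epstein and Thurston
showed that $\SL_n(\Z)$ is not automatic for $n\geq 3$, by an
isoperimetric argument that does not survive this freedom. We show
that $\SL_n(\Z)$ is not asynchronously automatic either. More
generally, an irreducible arithmetic lattice whose rational and real
ranks are equal and positive is asynchronously automatic only when
its symmetric space is real hyperbolic. Both facts come from a
restriction on the nilpotent subgroups of an asynchronously automatic
group. If such a subgroup has the cohomological dimension of the
whole group, then the normal forms must visit it often, and they can
do so only by repeating a fixed word. The places where the
repetitions begin then measure a central element of the subgroup, and
show that it is undistorted.
\end{abstract}

\maketitle

\begin{tabbing}
{\bf Contents}\\[1.5ex]
1. \hspace{.3em} \= {\it Introduction}\\[1ex]
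{\small\sc Part I}\\[.5ex]
2. \> {\it The language $L$}\\
3. \> {\it Runs}\\
4. \> {\it Runs and $N$}\\[1ex]
{\small\sc Part II}\\[.5ex]
5. \> {\it The cocycle $u$}\\
6. \> {\it The cone $\kappa$}\\
7. \> {\it $\kappa$ and $N$}\\[1ex]
{\small\sc Part III}\\[.5ex]
8. \> {\it The centre of $N$}\\
9. \> {\it $N$ and lattices --- Non-automaticity of $\SL_n(\Z)$}\\[1ex]
{\it References}
\end{tabbing}

\section{Introduction}

A normal form for an element of a finitely generated group may be
pictured as a path in the Cayley graph, leading from the unit to that
element. The group is \emph{automatic} when the normal forms can be
chosen so that a finite automaton recognizes them, and so that the
paths of two adjacent elements stay uniformly close when they are
traversed at equal speeds. It is \emph{asynchronously automatic} when
each of the two travellers may wait for the other (see \cite{E92},
Chapters 2 and 7, and \cite{BGSS91}; the precise definition is in
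Section~2).

The second class is much wider than the first. It contains the
Baumslag--Solitar groups, and every group acting cocompactly on a
locally finite tree with hyperbolic vertex stabilizers (see
\cite{HV23}). Its normal forms may be exponentially longer than
geodesics. Its members have Dehn functions that are at most
exponential (see \cite{E92}, Chapter~7) and good finiteness
properties (see \cite{G95}), but beyond that few obstructions are
known. A nilpotent group is asynchronously automatic only if it is
virtually abelian (see \cite{E92}, Chapter~8, and \cite{BG96} for an
extension to context-free languages), and Brady proved in \cite{B01}
that the fundamental groups of closed Sol manifolds are not
asynchronously automatic. (A survey is in \cite{R98}, Section~6.1.)

The group $\SL_n(\Z)$, for $n\geq 3$, is a standard example of a
group that is not automatic. Epstein and Thurston proved this by
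exhibiting cycles whose fillings are exponentially large (see
\cite{E92}, Chapter~10, and \cite{R22}, Section~2.2). Exponentially
long normal forms allow exponentially large fillings, and so their
argument leaves open whether $\SL_n(\Z)$ is asynchronously automatic.
The Dehn function does not help: it is exponential for $n=3$, and
quadratic for $n\geq 5$ (see \cite{Y13}). Nor is it enough to point
to a nilpotent subgroup, since asynchronous automaticity does not
pass to subgroups. That nilpotent subgroups are virtually abelian is
known for biautomatic groups (see \cite{GS91}), but that proof relies
on a second fellow-traveller condition, which we do not have. As far
as we know, the question has not been answered for any $n\geq 3$.

We answer it negatively for every $n\geq 3$
(Proposition~\ref{sl}). The same proof covers $\mathrm{Sp}_{2g}(\Z)$
for $g\geq 2$, and determines which irreducible arithmetic lattices
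with equal and positive rational and real ranks are asynchronously
automatic (Proposition~\ref{lattices}). These are consequences of one
general statement (Proposition~\ref{main}): \emph{if a finitely
generated torsion-free nilpotent subgroup $N$ of an asynchronously
automatic group $G$ has Hirsch length $d\geq 1$, and $G$ has rational
cohomological dimension $d$, then some central element of $N$ is
undistorted in $N$.} The unitriangular matrices in $\SL_n(\Z)$ have
the right dimension, and their centre is distorted.

The proof has three parts. The first part (Sections 2--4) is about
words. A normal form is called a \emph{run} when it ends in a high
power of a loop of the automaton. We show that two runs that end close
to each other also begin their repetitions close to each other. We
show too that a normal form that often comes near $N$ must do so along
runs, however far it strays between its visits. The latter is a
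relative form of a familiar pumping argument, which opposes free
monoids to polynomial growth (cf.\ \cite{G87} and \cite{E92},
Chapter~8).

The second part (Sections 5--7) is homological, and explains why
normal forms come near $N$ at all. A cycle can be filled by coning it
to the unit along normal forms, as is done in \cite{E92} (Chapter~10)
and \cite{G95}. We make no estimate of the size of this filling, and
ask only where it lies. Since $N$ has top dimension, the cone over the
boundary of a finite piece of $N$ has to cover that piece. The idea
that a cycle of top dimension cannot be avoided is known from coarse
duality (see \cite{KK05}) and from the extension of geodesics in
quasiflats (see \cite{BKS16}).

The third part (Sections 8--9) joins the other two. It finds
arbitrarily large balls of $N$ all of whose points are near ends of
runs. On such a ball the runs are parallel and central, and their
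lengths vary in a Lipschitz manner. This is impossible along a
distorted direction.

We do not settle the matter for all lattices. When the rational rank
is smaller than the real rank, as for the Hilbert modular groups or
for uniform lattices, our argument does not apply. It also says
nothing about nilpotent subgroups of lower dimension.

\vspace{3ex}
\noindent{\large\sc Part I}

\section{The language $L$}

Let $G$ be a group, let $A$ be a finite alphabet, and let
$w\mapsto\bar w$ be a homomorphism from the free monoid $A^*$ onto
$G$. We call $\bar w$ the \emph{value} of the word $w$. We write
$\ell(w)$ for the length of $w$, and $w(t)$ for the value of its
prefix of length $t$. The points $w(t)$, for $0\leq t\leq\ell(w)$,
make the \emph{path} of $w$.

For $g\in G$, let $|g|$ be the word length of $g$ with respect to the
values of the letters and their inverses. We put
$\dist(g,h)=|g^{-1}h|$, which is invariant under multiplication on the
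left, and $B(r)=\{g\in G\mid |g|\leq r\}$. The number of elements of a
finite set $X$ is $\#X$.

A $k$-\emph{matching} of the words $w$ and $w'$ is a sequence of pairs
$(s,t)$ that leads from $(0,0)$ to $(\ell(w),\ell(w'))$, in which each
coordinate increases at each step by $0$ or $1$, and in which always
$\dist(w(s),w'(t))\leq k$.

\begin{rem}\label{compose}
If $w$ and $w'$ have a $k$-matching, and $w'$ and $w''$ have a
$k'$-matching, then $w$ and $w''$ have a $(k+k')$-matching.
\end{rem}

\noindent Indeed, a time $t$ of $w'$ is matched with an interval of
times of $w$ and with an interval of times of $w''$. We cross the
product of these intervals monotonically, and then pass to $t+1$.

The group $G$ is \emph{asynchronously automatic} when, for some $A$,
there are a regular language $L\subseteq A^*$ that maps onto $G$ and a
number $k$ such that any $w,w'\in L$ with
$\dist(\bar w,\bar w')\leq 1$ have a $k$-matching. This is equivalent
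to the definition by two-tape automata, and $L$ can always be chosen
so that it maps \emph{bijectively} onto $G$ (see \cite{E92},
Chapter~7, \cite{S92} and \cite{NS94}). Up to the end of Section~8 we
fix $G$, a bijective $L$, and $k$. The word of $L$ with value $p$ is
$w_p$.

We fix also a deterministic finite automaton for $L$, with set of
states $Q$. The state reached by the word $\alpha$ is $q(\alpha)$. A
word is \emph{live} when it is a prefix of a word of $L$. This depends
only on $q(\alpha)$, and every live word can be completed to a word of
$L$ by fewer than $\#Q$ letters, which again depend only on
$q(\alpha)$.

\begin{lem}\label{basic}
There are functions $K$ and $D$ such that the following holds for all
live words $\alpha$ and $\alpha'$:
\begin{tabbing}
\hspace{1em}\=(\emph{uniq})\hspace{1.5em}\=if $q(\alpha)=q(\alpha')$
and $\bar\alpha=\bar\alpha'$, then $\alpha=\alpha'$;\\[.5ex]
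\>(\emph{mult})\>for each $g\in G$ there are at most $\#Q$ times $t$
with $\alpha(t)=g$;\\[.5ex]
\>(\emph{match})\>if $\dist(\bar\alpha,\bar\alpha')\leq r$, then
$\alpha$ and $\alpha'$ have a $K(r)$-matching;\\[.5ex]
\>(\emph{dep})\>if $\dist(\alpha(s),\alpha(t))\leq r$, then
$|s-t|\leq D(r)$.
\end{tabbing}
\end{lem}

\begin{proof}
For (\emph{uniq}), complete both words by the same letters and use the
bijectivity of $L$. Applied to the prefixes of $\alpha$, this gives
(\emph{mult}).

For (\emph{match}), a live word and its short completion have a
$\#Q$-matching, and the values of the two completions are at distance
at most $r+2\#Q$. By Remark~\ref{compose} we may take
$K(r)=k(r+2\#Q)+2\#Q$.

For (\emph{dep}), the subword of $\alpha$ between the times $s$ and
$t$ is determined, according to (\emph{uniq}), by the states at its
two ends and by its value. When the value is in $B(r)$, there are
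finitely many possibilities for these data, and $D(r)$ is the greatest
length of a subword that occurs.
\end{proof}

\noindent The function $D$ is the departure function of \cite{E92}
(Chapter~7).

\section{Runs}

A \emph{loop} at the state $q$ is a word that leads from $q$ to $q$. A
\emph{run} is a live word together with a factorization
\[
\alpha=\alpha_0v^j,\qquad j\geq 0,
\]
such that $v$ is a nonempty loop at $q(\alpha_0)$, and such that
$\alpha_0$ is not of the form $\beta v$ with $q(\beta)=q(\alpha_0)$.
We call $\alpha_0$ the \emph{stem}, $v$ the \emph{period} and $j$ the
\emph{exponent} of the run. Its \emph{shift} is
\[
g=_{df}\bar\alpha_0\,\bar v\,\bar\alpha_0^{-1}
=\bar\alpha\,\bar v\,\bar\alpha^{-1}.
\]
Every word $\alpha_0v^i$ is again a run, with the same stem and shift,
and its value is $g^i\bar\alpha_0$. So $g$ has infinite order, by
(\emph{uniq}). For $\ell(\alpha_0)\leq t\leq\ell(\alpha)-\ell(v)$ we
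have
\begin{tabbing}
\hspace{1em}(\emph{shift})\hspace{1.5em}$\alpha(t+\ell(v))=g\,\alpha(t)$.
\end{tabbing}

The next lemma says that a stem does not itself travel far in the
direction of the shift.

\begin{lem}\label{stem}
Let a run have stem $\alpha_0$ and shift $g$. For every $y\in G$ there
are at most $\#Q$ times $t$ with $\alpha_0(t)\in\langle g\rangle y$.
\end{lem}

\begin{proof}
Otherwise the automaton is in the same state at two such times. Then
$\alpha_0=\alpha_1\gamma\alpha_2$, where $\gamma$ is a nonempty loop
at $q(\alpha_1)$ and $\bar\alpha_1\bar\gamma=g^b\bar\alpha_1$ for some
integer $b$. The word $\beta=\alpha_1\alpha_2$ is live, it is shorter
than $\alpha_0$, and $q(\beta)=q(\alpha_0)$. For $v$ the period, we
have
\[
\bar\beta=g^{-b}\bar\alpha_0=\bar\alpha_0\bar v^{-b}.
\]
If $b\leq 0$, then (\emph{uniq}) gives $\beta=\alpha_0v^{-b}$, which
is too long. If $b>0$, then (\emph{uniq}) gives $\alpha_0=\beta v^b$,
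which the definition of a run forbids.
\end{proof}

We can now compare two runs that end near each other.

\begin{prop}\label{neighbours}
For every integer $r\geq 1$ there are numbers $J\geq 1$ and $E$ with
the following property. Let $\alpha=\alpha_0v^j$ and
$\alpha'=\alpha_0'v'^{\,j'}$ be runs, with shifts $g$ and $g'$, such
that
\[
\ell(v),\ell(v')\leq r,\qquad j,j'\geq J,\qquad
\dist(\bar\alpha,\bar\alpha')\leq r.
\]
Then $g^a=g'^{\,a'}$ for some $a,a'\geq 1$, and
$\dist(\bar\alpha_0,\bar\alpha_0')\leq E$.
\end{prop}

\begin{proof}
Let $K=K(r)$ and $J=r\cdot\#B(K)$, and take a $K$-matching of $\alpha$
and $\alpha'$. Let $(s_0,t_0)$ be its first pair with
$s_0\geq\ell(\alpha_0)$ and $t_0\geq\ell(\alpha_0')$. One of these two
inequalities is an equality, and by symmetry we may suppose that
$s_0=\ell(\alpha_0)$.

For $1\leq i\leq J$ let $s_i=s_0+i\,\ell(v)$, and choose a pair
$(s_i,t_i)$ of the matching. Then $t_0\leq t_1\leq\ldots\leq t_J$. The
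elements $\alpha(s_i)^{-1}\alpha'(t_i)$ are in $B(K)$. Hence there are
indices $i<i'$ for which these elements coincide and $t_i\equiv t_{i'}$
modulo $\ell(v')$. Put $a=i'-i$ and $a'=(t_{i'}-t_i)/\ell(v')$. By
(\emph{shift}) for $\alpha$ we have
$\alpha'(t_{i'})=g^a\alpha'(t_i)$, and by (\emph{shift}) for $\alpha'$
we have $\alpha'(t_{i'})=g'^{\,a'}\alpha'(t_i)$. So $g^a=g'^{\,a'}$.
Since $g$ has infinite order, $a'\geq 1$.

Let $O=\langle g\rangle\bar\alpha_0$. Every point $\alpha(s)$ with
$s\geq s_0$ is within $r$ of $O$. Hence $\alpha'(t)$ is within $K+r$
of $O$ for $t_i\leq t\leq t_{i'}$. By (\emph{shift}), every point
$\alpha'(t)$ with $t\geq\ell(\alpha_0')$ is obtained from one of those
by multiplying on the left with a power of $g'^{\,a'}=g^a$. Such a
multiplication preserves $O$, so all these points are within $K+r$ of
$O$.

Consider now the times $t$ with $\ell(\alpha_0')\leq t\leq t_0$. Each
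is matched with a time $s\leq s_0$, and then $\alpha_0(s)$ is within
$2K+r$ of $O$. So $\alpha_0(s)$ lies in one of the sets
$\langle g\rangle\bar\alpha_0b$ with $b\in B(2K+r)$. By
Lemma~\ref{stem} there are at most $\#Q\cdot\#B(2K+r)$ such times $s$.
By (\emph{mult}) each of them is matched with at most
$\#Q\cdot\#B(K)$ times $t$. Therefore
\[
\dist(\bar\alpha_0,\bar\alpha_0')\leq K+t_0-\ell(\alpha_0')
\leq K+(\#Q)^2\cdot\#B(K)\cdot\#B(2K+r),
\]
and we take the right-hand side for $E$.
\end{proof}

\section{Runs and $N$}

From here on, up to the end of Section~8, $N$ is a finitely generated
torsion-free nilpotent subgroup of $G$, of Hirsch length $d\geq 1$. We
fix a finite generating set $S$ of $N$ closed under inverses. The word
length with respect to $S$ is $|n|_N$, and
$B_N(\rho)=\{n\in N\mid |n|_N\leq\rho\}$.

For $q$ the state of a live word and $c\in G$, let $M(q,c)$ be the
monoid of those loops at $q$ whose value is in $c^{-1}Nc$.

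\begin{lem}\label{cyclic}
The monoid $M(q,c)$ consists of the powers of a single word.
\end{lem}

\begin{proof}
By (\emph{uniq}), distinct members of $M(q,c)$ have distinct values.
Two words that do not commute generate a free monoid of rank two (see
\cite{L83}, Chapter~1), and $c^{-1}Nc$ contains no such monoid,
because it has polynomial growth. So $M(q,c)$ is commutative.

Suppose it contains a nonempty word, and let $v$ be a shortest one. If
$\gamma\in M(q,c)$ is nonempty, then $v\gamma=\gamma v$ shows that
$\gamma=v\gamma'$ for some word $\gamma'$. The automaton is
deterministic, so $\gamma'$ is a loop at $q$, and its value is in
$c^{-1}Nc$. By induction on the length, $\gamma$ is a power of $v$.
\end{proof}

For given numbers $R$, $P$ and $J$, we say that $x\in N$ is
$(R,P,J)$-\emph{good} when there is a run $\alpha$ with
$\dist(x,\bar\alpha)\leq R$, whose period has length at most $P$, whose
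exponent is at least $J$, and whose shift is in $N$.

\begin{prop}\label{visits}
For every $R$ there is a $P$ such that the following holds for every
$J\geq 1$ and every $w\in L$. Among the elements of $N$ that are
within $R$ of the path of $w$, at most $J\cdot\#Q\cdot(\#B(R))^2$ fail
to be $(R,P,J)$-good.
\end{prop}

\begin{proof}
Choose one element $c$ in each coset $Nc$ that meets $B(R)$. For these
$c$, a prefix $\alpha$ of $w$ is \emph{of type} $(q,c)$ when
$q(\alpha)=q$ and $\bar\alpha\in Nc$. There are at most
$\#Q\cdot\#B(R)$ types, and every prefix whose value is within $R$ of
$N$ has a type. Let $P$ bound the lengths of the generators of the
corresponding monoids $M(q,c)$.

Let $\alpha_0$ be the shortest prefix of $w$ of type $(q,c)$. Every
prefix of that type is $\alpha_0\gamma$ with $\gamma\in M(q,c)$. If
this monoid is trivial, there is only one such prefix. Otherwise, by
Lemma~\ref{cyclic}, each of them is $\alpha_0v^j$, where $v$ generates
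$M(q,c)$. These words are runs: if we had $\alpha_0=\beta v$ with
$q(\beta)=q$, then $\beta$ would be a shorter prefix of type $(q,c)$.
Their shift is in $N$, since $\bar\alpha_0\in Nc$ and
$\bar v\in c^{-1}Nc$.

So in each type all the prefixes, save at most $J$, are runs of the
required kind. The value of each exceptional prefix is within $R$ of
at most $\#B(R)$ points.
\end{proof}

\noindent Note that nothing was assumed about the behaviour of the
path between its visits to the neighbourhood of $N$.

\vspace{3ex}
\noindent{\large\sc Part II}

\section{The cocycle $u$}

We assume now, up to the end of Section~8, that
\begin{tabbing}
\hspace{1em}(\emph{dim})\hspace{1.5em}$\cd G\leq d$.
\end{tabbing}
This means that $H^{d+1}(G;M)=0$ for every $\Q G$-module $M$. It holds
whenever $G$ has virtual cohomological dimension at most $d$. We use
(\emph{dim}) only in the present section.

A $j$-\emph{simplex} is a tuple $(p_0,\ldots,p_j)$ of elements of $G$,
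which are its \emph{vertices}. Its \emph{diameter} is measured with
$\dist$. A $j$-\emph{chain} is a finite rational combination of
$j$-simplices. The chains make the space $C_j(G)$, on which $G$ acts
by multiplication on the left. With the usual boundary $\partial$, and
with the empty tuple as the only $(-1)$-simplex, this is the augmented
standard resolution of $\Q$ over $\Q G$. In particular, every cycle is
a boundary. The chains with vertices in $N$ make the subcomplex
$C_*(N)$.

The group $N$ is the fundamental group of a closed orientable
aspherical manifold of dimension $d$ (see \cite{R72}, Chapter~II). We
fix a chain $\omega\in C_d(N)$ whose image in the coinvariants
$C_d(N)_N$ represents the fundamental class. Poincar\'e duality (see
\cite{B82}, Section VIII.10) says that for every $\Q N$-module $M$ the
map
\begin{tabbing}
\hspace{1em}(\emph{dual})\hspace{1.5em}$H^d(N;M)\str M_N$,\quad
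$[\psi]\mapsto[\psi(\omega)]$,
\end{tabbing}
is an isomorphism.

\begin{lem}\label{cocycle}
There is a linear map $u\!:C_d(G)\str\Q$ such that
\begin{tabbing}
\hspace{1em}\={\rm($u1$)}\hspace{1.5em}\=$u$ vanishes on
boundaries;\\[.5ex]
\>{\rm($u2$)}\>for every $r$, only finitely many simplices $\sigma$ of
diameter at most $r$\\
\>\>have $u(\sigma)\neq 0$;\\[.5ex]
\>{\rm($u3$)}\>$\sum_{n\in N}u(n\omega)\neq 0$.
\end{tabbing}
\end{lem}

\noindent The sum in ($u3$) is finite because of ($u2$).

\begin{proof}
Let $W$ be the $\Q G$-module coinduced from the $\Q N$-module $\Q N$.
By Shapiro's lemma (see \cite{B82}, Section III.6), restriction to $N$
followed by the canonical map $W\str\Q N$ is an isomorphism from
$H^d(G;W)$ to $H^d(N;\Q N)$. The latter is not zero, by (\emph{dual}).

Take a surjection $\Phi\str W$ from a free $\Q G$-module $\Phi$. By
(\emph{dim}), the map $H^d(G;\Phi)\str H^d(G;W)$ is onto. So there is
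an equivariant cocycle $\varphi\!:C_d(G)\str\Phi$ whose restriction to
$N$ has nonzero image in $H^d(N;\Q N)$. By (\emph{dual}), the image of
$\varphi(\omega)$ in $(\Q N)_N$ is not zero. Hence its image in
$\Phi_N$ is not zero.

The space $\Phi$ has a basis over $\Q$ that $G$ permutes freely, and
the $N$-orbits of this basis make a basis of $\Phi_N$. So for some
basis element $b$ the coefficients in $\varphi(\omega)$ of the
elements $n^{-1}b$, for $n\in N$, have a nonzero sum. Let $u(\sigma)$
be the coefficient of $b$ in $\varphi(\sigma)$. Then ($u1$) holds
because $\varphi$ is a cocycle.

For $g\in G$, the number $u(g\sigma)$ is the coefficient of $g^{-1}b$
in $\varphi(\sigma)$. This gives ($u3$). It also shows that $u$ is
nonzero on only finitely many simplices of each $G$-orbit. The
simplices of diameter at most $r$ make finitely many orbits, and
($u2$) follows.
\end{proof}

\section{The cone $\kappa$}

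We say that a chain is $r$-\emph{small along} the word $w$ when each
of its simplices has diameter at most $r$, and has all its vertices
within $r$ of the path of $w$.

\begin{lem}\label{tube}
For every $r$ there is an $r'$ such that, for all $w\in L$ and
$j\geq 1$, every $j$-cycle that is $r$-small along $w$ is the boundary
of a chain that is $r'$-small along $w$.
\end{lem}

\begin{proof}
Let $z$ be such a cycle. For each of its vertices $p$ choose a time
$\pi(p)$ such that $f(p)=w(\pi(p))$ is within $r$ of $p$. The prism
operator
\[
(p_0,\ldots,p_j)\mapsto
\sum_{i=0}^j(-1)^i(p_0,\ldots,p_i,f(p_i),\ldots,f(p_j))
\]
shows that $f_*z-z$ is the boundary of a chain that is $3r$-small
along $w$.

Let $m=\max(1,D(3r))$, and let $\Delta$ be the simplicial complex on
$\{0,\ldots,\ell(w)\}$ whose faces are the sets of diameter at most
$m$. By (\emph{dep}), $\pi_*z$ is a cycle of ordered simplices of
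$\Delta$. The complex $\Delta$ is contractible: every face that
contains the greatest vertex remains a face when the preceding vertex
is added, so the vertices can be retracted one after another. Hence
$\pi_*z$ bounds in $\Delta$. Applying $t\mapsto w(t)$, we find that
$f_*z$ is the boundary of a chain that is $m$-small along $w$. We take
$r'=\max(3r,m)$.
\end{proof}

\begin{lem}\label{cone}
For every $\lambda$ there are a number $R_1$ and a linear map $\kappa$
with the following properties. The map $\kappa$ is defined on the
simplices $\sigma$ of dimension at most $d-1$ and diameter at most
$\lambda$, and it raises the dimension by one. For
$\sigma=(p_0,\ldots,p_j)$ with $j\geq 0$, the chain $\kappa\sigma$ is
$R_1$-small along $w_{p_0}$, and
\begin{tabbing}
\hspace{1em}(\emph{cone})\hspace{1.5em}$\partial\kappa\sigma=
\sigma-\kappa\partial\sigma$.
\end{tabbing}
\end{lem}

\begin{proof}
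To the empty simplex we assign the $0$-simplex $(1)$. For $p\in G$ we
put
\[
\kappa(p)=\sum_{0\leq t<\ell(w_p)}(w_p(t),w_p(t+1)).
\]
This chain is $1$-small along $w_p$, and satisfies (\emph{cone}).

Suppose $\kappa$ has been defined below the dimension $j\geq 1$, with
the constant $r$ in place of $R_1$, and let $\sigma=(p_0,\ldots,p_j)$.
By (\emph{cone}) for the faces of $\sigma$, the chain
$\sigma-\kappa\partial\sigma$ is a cycle. Each face begins with $p_0$
or with $p_1$, and by (\emph{match}) the path of $w_{p_1}$ is within
$K(\lambda)$ of the path of $w_{p_0}$. So this cycle is
$(r+K(\lambda)+\lambda)$-small along $w_{p_0}$. We take for
$\kappa\sigma$ the filling given by Lemma~\ref{tube}. The new constant
does not depend on $\sigma$, and the induction stops at the dimension
$d-1$.
\end{proof}

\noindent We have no bound on the number of simplices of
$\kappa\sigma$, or on their coefficients, and we will need none.

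\section{$\kappa$ and $N$}

For a finite set $F\subseteq N$, let $\partial_\rho F$ be the set of
all $p\in N$ such that $pB_N(\rho)$ meets both $F$ and $N\setminus F$.

\begin{prop}\label{shadow}
There are numbers $R$ and $\rho_0$ such that, for every finite
$F\subseteq N$ and every $x\in F\setminus\partial_{\rho_0}F$, there is
a $p\in\partial_{\rho_0}F$ for which the path of $w_p$ passes within
$R$ of $x$.
\end{prop}

\begin{proof}
The image of $\omega$ in the coinvariants is a cycle. So we have a
finite sum
\[
\partial\omega=\sum_i(\eta_i-m_i\eta_i),\qquad
\eta_i\in C_{d-1}(N),\quad m_i\in N.
\]
Let $\lambda$ bound the diameters of the simplices of the chains
$\eta_i$, and take $\kappa$ and $R_1$ from Lemma~\ref{cone}. Choose
$\rho_0$ so large that $u(n\omega)=0$ whenever $|n|_N>\rho_0$, and
that $|m_i|_N+|y|_N\leq\rho_0$ for every $i$ and every vertex $y$ of
$\eta_i$.

Let $\omega_F=\sum_{n\in F}n\omega$. Then $\partial\omega_F$ is a
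combination of the chains $n\eta_i$ for which exactly one of $n$ and
$nm_i^{-1}$ is in $F$. So its simplices have diameter at most
$\lambda$, and their vertices are in $\partial_{\rho_0}F$.

Put $u_x(\sigma)=u(x^{-1}\sigma)$. Since $xB_N(\rho_0)\subseteq F$, we
obtain from ($u3$) that
\[
u_x(\omega_F)=\sum_{n\in N}u(n\omega)\neq 0.
\]
By (\emph{cone}), the chain $\omega_F-\kappa\partial\omega_F$ is a
cycle, and hence a boundary. So ($u1$) gives
$u_x(\kappa\partial\omega_F)\neq 0$.

It follows that for some simplex $\sigma=(p,\ldots)$ of
$\partial\omega_F$ the chain $\kappa\sigma$ contains a simplex $\tau$
with $u(x^{-1}\tau)\neq 0$. The diameter of $\tau$ is at most $R_1$.
By ($u2$), its vertices are within $R_2$ of $x$, where $R_2$ depends
only on $u$ and $R_1$. They are also within $R_1$ of the path of
$w_p$. We take $R=R_1+R_2$.
\end{proof}

We keep this $R$, and we take for it the number $P$ of
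Proposition~\ref{visits}. Instead of $(R,P,J)$-good we say from now on
just $J$-\emph{good}.

\begin{prop}\label{balls}
For all $J\geq 1$ and $\rho$ there is an $x_0\in N$ such that every
element of $x_0B_N(\rho)$ is $J$-good.
\end{prop}

\begin{proof}
Let $F\subseteq N$ be finite. By Propositions \ref{shadow} and
\ref{visits}, the number of elements of $F$ that are not $J$-good is
at most
\[
\nu=\#\partial_{\rho_0}F\cdot\bigl(1+J\cdot\#Q\cdot(\#B(R))^2\bigr).
\]
If $x_0\in F$ does not have the required property, then either
$x_0\in\partial_\rho F$, or $x_0B_N(\rho)$ contains one of these
elements. So there are at most
$\#\partial_\rho F+\nu\cdot\#B_N(\rho)$ such points $x_0$.

The group $N$ is amenable. So we can choose a nonempty $F$ for which
$\#\partial_{\rho_0}F/\#F$ and $\#\partial_\rho F/\#F$ are as small as
we please, and then the last bound is smaller than $\#F$.
\end{proof}

\vspace{3ex}
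\noindent{\large\sc Part III}

\section{The centre of $N$}

In a torsion-free nilpotent group roots are unique, and the factors of
the upper central series are torsion-free (see \cite{KM79},
Section~16.2). We need two consequences of that.

\begin{rem}\label{roots}
Let $x,y\in N$ and $a,a'\geq 1$. If $x^a$ commutes with $y^{a'}$, then
$x$ commutes with $y$.
\end{rem}

\begin{rem}\label{conj}
Let $x,y\in N$, with $x\neq 1$, and let $a,a'\geq 1$. If
$yx^{a'}y^{-1}=x^a$, then $x$ commutes with $y$.
\end{rem}

\noindent The first remark is obtained by extracting roots twice. For
the second, divide $N$ by the last term of the upper central series
that does not contain $x$. In the quotient, $x$ is central and has
infinite order. So $a=a'$, and the first remark applies.

An element $g$ of $N$ is \emph{undistorted in} $N$ when there is an
$H$ such that $i\leq H(1+|g^i|_N)$ for all $i\geq 1$. We state the
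general result with all its assumptions.

\begin{prop}\label{main}
Let $G$ be an asynchronously automatic group, and let $N$ be a
finitely generated torsion-free nilpotent subgroup of $G$ of Hirsch
length $d\geq 1$. If $\cd G\leq d$, then some central element of $N$
is undistorted in $N$.
\end{prop}

\begin{proof}
We first fix the constants. Let $r$ be an integer such that $r\geq P$
and $r\geq 2R+|s|$ for every $s\in S$. Let $J$ and $E$ be given for
this $r$ by Proposition~\ref{neighbours}. Let $T$ be the finite set
$N\cap B(2R+P)$.

The centre of $N$ is a finitely generated free abelian group. Let
$\|z\|$ be the sum of the absolute values of the coordinates of a
central element $z$ in some fixed basis, so that $\|z^i\|\geq i$ when
$z\neq 1$ and $i\geq 1$. Let $H$ be the greatest value of $\|z\|$ for
$z$ central in $N$ with $|z|\leq E+r$.

Take any $\rho\geq\#T$. By Proposition~\ref{balls} there is a ball
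$U=x_0B_N(\rho)$ that consists of $J$-good elements. For each $x\in U$
choose a run $\alpha_x$ that witnesses this. Let it have stem
$\beta_x$, period $v_x$, exponent $j_x$ and shift $g_x\in N$. We write
$g$ for $g_{x_0}$. Since
\[
x^{-1}g_xx=(x^{-1}\bar\alpha_x)\,\bar v_x\,(x^{-1}\bar\alpha_x)^{-1},
\]
we have $x^{-1}g_xx\in T$. If $x$ and $xs$ are in $U$, with $s\in S$,
then Proposition~\ref{neighbours} applies to $\alpha_x$ and
$\alpha_{xs}$. As $U$ is connected by such steps, any two of the
elements $g_x$ have a common positive power. By Remark~\ref{roots},
they all have the same centralizer in $N$.

\vspace{1ex}

\emph{The shifts are central.} Let $s\in S$. The points $x_0s^i$, for
$0\leq i\leq\#T$, are in $U$. So there are $i<i'$ such that
$x=x_0s^i$ and $x'=x_0s^{i'}$ satisfy
$x^{-1}g_xx=x'^{-1}g_{x'}x'$. This means that $g_{x'}=yg_xy^{-1}$,
where
\[
y=x'x^{-1}=(x_0sx_0^{-1})^{i'-i}.
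\]
We have $g_x^a=g_{x'}^{a'}$ for some $a,a'\geq 1$, and hence
$yg_x^{a'}y^{-1}=g_x^a$. By Remarks \ref{conj} and \ref{roots}, the
element $x_0sx_0^{-1}$ commutes with $g_x$, and so with $g$. These
elements generate $N$. Therefore $g$ is central in $N$, and so is
every $g_x$. In particular, $g=x_0^{-1}gx_0\in T$.

\vspace{1ex}

\emph{The lengths of the runs vary slowly.} For $x\in U$ let
$e_x=g_x^{j_x}$, which is central in $N$. We have
$\bar\beta_x=e_x^{-1}\bar\alpha_x$, and so $\bar\beta_x$ is within $R$
of $e_x^{-1}x$. If $x$ and $xs$ are in $U$, then
$\dist(\bar\beta_x,\bar\beta_{xs})\leq E$ by
Proposition~\ref{neighbours}. Hence
\[
|e_xe_{xs}^{-1}s|=\dist(e_x^{-1}x,\,e_{xs}^{-1}xs)\leq E+2R,
\]
and so $\|e_xe_{xs}^{-1}\|\leq H$. Adding up along a geodesic of $N$
that starts at $x_0$, we obtain for every $x\in U$
\begin{tabbing}
\hspace{1em}(\emph{slow})\hspace{1.5em}$\|e_{x_0}e_x^{-1}\|\leq
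H\,|x_0^{-1}x|_N$.
\end{tabbing}

\emph{Along the shift they vary at full speed.} Let $i\geq 1$ be such
that $|g^i|_N\leq\rho$, and let $x=x_0g^i=g^ix_0$, which is in $U$.
The run $\alpha_{x_0}v_{x_0}^i$ has the stem $\beta_{x_0}$, and its
value $g^i\bar\alpha_{x_0}$ is within $R$ of $x$. So
Proposition~\ref{neighbours} applies to this run and $\alpha_x$, and
gives $\dist(\bar\beta_{x_0},\bar\beta_x)\leq E$. Hence
\[
|e_{x_0}e_x^{-1}g^i|=\dist(e_{x_0}^{-1}x_0,\,e_x^{-1}x)\leq E+2R,
\]
and so
\begin{tabbing}
\hspace{1em}(\emph{fast})\hspace{1.5em}$\|e_{x_0}e_x^{-1}g^i\|\leq H$.
\end{tabbing}

From (\emph{slow}) and (\emph{fast}) we get
$i\leq\|g^i\|\leq H(1+|g^i|_N)$, for every $i\geq 1$ with
$|g^i|_N\leq\rho$. The element $g$ may depend on $\rho$, but it lies
in the finite set $T$, and neither $T$ nor $H$ depends on $\rho$. So
one central element $g$ serves for arbitrarily large $\rho$. For this
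$g$ the inequality holds for all $i\geq 1$.
\end{proof}

\section{$N$ and lattices --- Non-automaticity of $\SL_n(\Z)$}

It remains to find groups in which a nilpotent subgroup of top
dimension has a distorted centre. We rely on the following theorem of
Borel and Serre (see \cite{BS73}, Section 11.4). Let $\Gamma$ be an
arithmetic subgroup of a connected semisimple algebraic group
${\mathbf G}$ over $\Q$, and let $X$ be the symmetric space of
${\mathbf G}(\R)$. Then the virtual cohomological dimension of
$\Gamma$ is $\dim X-\mathrm{rank}_{\Q}{\mathbf G}$.

\begin{prop}\label{lattices}
Let ${\mathbf G}$ be a connected almost $\Q$-simple algebraic group
over $\Q$ with
$\mathrm{rank}_{\Q}{\mathbf G}=\mathrm{rank}_{\R}{\mathbf G}\geq 1$.
An arithmetic subgroup $\Gamma$ of ${\mathbf G}$ is asynchronously
automatic if and only if $X$ is a real hyperbolic space.
\end{prop}

\begin{proof}
If $X$ is real hyperbolic, then $\Gamma$ is virtually a geometrically
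finite hyperbolic group, and so it is even automatic (see \cite{E92},
Chapters 4 and 11). Suppose $X$ is not real hyperbolic.

Let $V$ be the group of real points of the unipotent radical of a
minimal parabolic $\Q$-subgroup. The two ranks being equal, a maximal
$\Q$-split torus is also a maximal $\R$-split torus. So $V$ is the
nilpotent factor of an Iwasawa decomposition, and
$\dim V=\dim X-\mathrm{rank}_{\Q}{\mathbf G}$. The group
$N=\Gamma\cap V$ is a cocompact lattice in $V$. It is finitely
generated, torsion-free and nilpotent, and its Hirsch length is
$\dim V$ (see \cite{R72}, Chapter~II). By the theorem of Borel and
Serre, (\emph{dim}) holds.

We check next that the centre of the Lie algebra $\mathfrak v$ of $V$
is contained in $[\mathfrak v,\mathfrak v]$. The restricted root
system is irreducible, and it is not of type $A_1$, since $X$ is not
real hyperbolic. For a simple root $\alpha$, every nonzero $Y$ in the
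root space $\mathfrak g_\alpha$ belongs to an $\mathfrak{sl}_2$-triple
whose semisimple element is the coroot of $\alpha$. So
$\mathrm{ad}\,Y\!:\mathfrak g_\beta\str\mathfrak g_{\beta+\alpha}$ is
one-one when $\langle\beta,\alpha\rangle<0$, and it is onto when
$\langle\beta+\alpha,\alpha\rangle>0$.

A positive root $\gamma$ that is not simple has
$\langle\gamma,\alpha\rangle>0$ for some simple $\alpha$. Hence
$\mathfrak g_\gamma=[Y,\mathfrak g_{\gamma-\alpha}]\subseteq
[\mathfrak v,\mathfrak v]$. On the other hand, no $Y$ as above is
central. If the rank is at least two, there is a simple root $\beta$
with $\langle\beta,\alpha\rangle<0$. If the rank is one, then
$[Y,\mathfrak g_\alpha]=\mathfrak g_{2\alpha}\neq 0$. The centre of
$\mathfrak v$ is the sum of its intersections with the root spaces,
and so it lies in $[\mathfrak v,\mathfrak v]$.

The centre of $N$ is contained in the centre of $V$, and $[N,N]$ has
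finite index in $N\cap[V,V]$ (see \cite{R72}, Chapter~II). So every
central element $g$ of $N$ has a positive power in $[N,N]$. In a
finitely generated nilpotent group such an element satisfies
$|g^i|_N/i\str 0$ (see \cite{O01}). By Proposition~\ref{main}, the
group $\Gamma$ is not asynchronously automatic.
\end{proof}

Among the groups excluded by this proposition are the Chevalley groups
of irreducible root systems of rank at least two, over $\Z$ or over
the integers of an imaginary quadratic field. So are the Picard
modular groups, and the groups $\mathrm{SO}(p,q;\Z)$ of the standard
form for $p,q\geq 2$ and $p+q\geq 5$.

Proposition~\ref{main} applies also outside the semisimple groups. The
integral Heisenberg group has Hirsch length three, and its centre is
generated by a commutator $[x,y]$, for which
$[x,y]^{m^2}=[x^m,y^m]$. This yields the following.

\begin{prop}
An asynchronously automatic group of rational cohomological dimension
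at most three does not contain the integral Heisenberg group.
\end{prop}

\noindent For example, $\Z^2\rtimes\SL_2(\Z)$ is not asynchronously
automatic.

The case we began with is contained in Proposition~\ref{lattices}, but
it needs nothing about root systems, and we end with its direct proof.

\begin{prop}\label{sl}
For $n\geq 3$, the group $\SL_n(\Z)$ is not asynchronously automatic.
\end{prop}

\begin{proof}
The virtual cohomological dimension of $\SL_n(\Z)$ is $n(n-1)/2$. This
is the Hirsch length of the subgroup $N$ of upper unitriangular
matrices. Let $e_{ij}$ be the elementary matrices. The central
elements of $N$ are the powers $g=e_{1n}^a$, and since $n\geq 3$ we
have
\[
g^{m^2}=[e_{12}^{am},\,e_{2n}^m].
\]
So $|g^{m^2}|_N$ grows at most linearly in $m$, and no central element
is undistorted in $N$. It remains to apply Proposition~\ref{main}.
\end{proof}

\noindent Since $\SL_2(\Z)$ is virtually free, and hence automatic,
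the bound on $n$ cannot be lowered.

\end{document}
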